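\documentclass[letterpaper]{article}
\usepackage[margin=1.4in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmmain}{Theorem \ref{th:main}}
\newtheorem*{corgroups}{Corollary \ref{cor:groups}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\dom}{\mathfrak{S}}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\pnest}{\sqsubset}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{\textbf{\Large Hierarchical hyperbolicity of buildings}}
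\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a thick building is hierarchically hyperbolic, or equivalently coarse median of finite rank, if and only if its Coxeter diagram has no irreducible affine subdiagram with three or more vertices. This extends Haettel's classification from affine buildings to buildings of every type. The proof also shows that every irreducible non-affine building has hyperbolic $1$--skeleton, and that every finitely generated Coxeter group is a hierarchically hyperbolic space.
\end{abstract}

\section{Introduction}

A metric space is hierarchically hyperbolic if its large scale geometry can be recovered from a family of projections to Gromov hyperbolic spaces, organized like the subsurface projections of Masur and Minsky \cite{MM}. The notion is due to Behrstock, Hagen and Sisto \cite{BHS1,BHS2}. It provides a distance formula, and a coarse median in the sense of Bowditch \cite{Bow13}. Here we determine which thick buildings have such a structure. Our buildings have finite rank, carry the gallery metric, and need not be locally finite. The terminology is reviewed in \S\ref{sec:background}.

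Some buildings are coarse median for evident reasons: they are Gromov hyperbolic, or they are right-angled and hence quasi-isometric to CAT(0) cube complexes. Affine buildings behave quite differently.

\begin{theorem}[Haettel \cite{Hae}]\label{th:haettel}
A thick affine building admits a coarse median if and only if its spherical type is $A_1^r$, that is, if and only if it is a product of trees.
\end{theorem}

Many buildings, including many of those attached to Kac--Moody groups, are neither hyperbolic, right-angled nor affine. The problem has been open even for thin buildings: Cashen, Chu and Tao \cite{CCT} record that it is not known whether the Davis complex of a Coxeter group is hierarchically hyperbolic.

Let $(W,S)$ be a Coxeter system. We call a subset of $S$ \define{higher affine} if it is irreducible, affine, and has at least three elements, and we use the same term for residues of that type. Our main theorem says that these subsets are the only obstruction.

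\begin{theorem}\label{th:main}
For a thick building $\Delta$ of type $(W,S)$, the following are equivalent:
\begin{enumerate}
\item $\Delta$ is a hierarchically hyperbolic space.
\item $\Delta$ is a coarse median space of finite rank.
\item No subset of $S$ is higher affine.
\end{enumerate}
\end{theorem}

The implication $(3)\Rightarrow(1)$ comes from a structure that is present in all buildings.

\begin{theorem}\label{th:structure}
Every building $\Delta$ of type $(W,S)$ has a relatively hierarchically hyperbolic structure which is invariant under all type-preserving automorphisms and whose constants depend only on $(W,S)$. Each space in this structure is uniformly hyperbolic or uniformly quasi-isometric to a higher affine residue of $\Delta$.

If all higher affine residues of $\Delta$ are thin, then $\Delta$ is a hierarchically hyperbolic space. In particular, every finitely generated Coxeter group is a hierarchically hyperbolic space.
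\end{theorem}

The role of the curve complex is played by the building itself, viewed as a simplicial complex. Its $1$--skeleton is quasi-isometric to the graph $\C\Delta$ whose vertices are the chambers, with two chambers adjacent when they lie in a common proper residue. To estimate distances in $\C\Delta$, call a gallery \define{full} if its type involves every element of $S$. Cut a gallery $\gamma$ into \define{blocks} by repeatedly removing the longest initial subgallery that is not full, and let $b(\gamma)$ be the number of blocks.

\begin{theorem}\label{th:hyperbolic}
Suppose that $S$ is irreducible and is neither spherical nor higher affine. There are constants $\delta,h,\lambda$ such that the following holds for every building $\Delta$ of type $(W,S)$. The graph $\C\Delta$ is $\delta$--hyperbolic. Each minimal gallery $\gamma$ from $x$ to $y$ lies in the $h$--neighborhood of each geodesic of $\C\Delta$ from $x$ to $y$, and
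\[ d_\C(x,y)\le b(\gamma)\le \lambda\, d_\C(x,y)+\lambda. \]
\end{theorem}

\begin{remark}[Cubulations]
A Coxeter group without higher affine subsets is cocompactly cubulated and virtually special \cite{NR,CMu,HW}, and so it was known to be a hierarchically hyperbolic space \cite{BHS1}. This route is not available for thick buildings. For example, let the diagram be a path with seven vertices and all labels $6$. It has no affine subdiagram, and $W$ contains $\mathbb{Z}^2$. Over a large finite field, a complete Kac--Moody group of this type has property (T) \cite{DJ}. Thus its building has no equivariant cubical model, although Theorem \ref{th:structure} gives it an invariant hierarchically hyperbolic structure.
\end{remark}

\begin{remark}[Thin affine residues]
The second part of Theorem \ref{th:structure} uses a choice of coordinates on each higher affine residue, and the result need not be invariant. This is unavoidable, since the $(3,3,3)$ triangle group is not a hierarchically hyperbolic group \cite{PS}. Outside the cases covered by Theorems \ref{th:main} and \ref{th:structure}, namely for certain buildings that are neither thick nor thin, we obtain only the relative structure.
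\end{remark}

Invariance has the following consequence for groups.

\begin{corollary}\label{cor:groups}
Let $\Gamma$ act properly and cocompactly, preserving types, on a locally finite building with no higher affine residues. Then $\Gamma$ is a hierarchically hyperbolic group. In particular, it has a largest acylindrical action on a hyperbolic space.
\end{corollary}

The work closest to ours is that of Cashen, Chu and Tao \cite{CCT}. They prove that coning off the wide parabolic subcomplexes of a Davis complex gives a hyperbolic space, and they establish Coxeter group versions of the large link and bounded geodesic image properties. Their arguments rest on Caprace's analysis of grids of walls \cite{Cap,CMa}. Lemmas \ref{lem:commute} and \ref{lem:few} below are statements of the same kind, which we prove directly. In the negative direction, Munro and Petyt \cite{MP} obstruct coarse medians using branching flats whose dimension is at least the rank. The flats that arise in Theorem \ref{th:main} can have smaller dimension than other flats in $\Delta$.

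\paragraph{Outline of proof.}
The difference of two nested roots is a vector with nonnegative coefficients, and its height can be measured from any chamber. In \S\ref{sec:minimizers} we examine this vector at a chamber where the height is least. The outcome is that a wall which crosses a long chain of walls filling a residue $R$ must cut the product region of $R$. In \S\ref{sec:progress} we deduce that a minimal gallery with many blocks makes definite progress in $\C\Delta$, and we prove Theorem \ref{th:hyperbolic}.

Walls belong to apartments, and three chambers need not share an apartment. Lemma \ref{lem:visible} deals with this difficulty: if two chambers have distant projections to a domain, then a minimal gallery between them passes through its product region. The axioms of hierarchical hyperbolicity follow in \S\ref{sec:hierarchy}. The same lemma shows that certain projections are locally constant in an asymptotic cone. In \S\ref{sec:flats} this takes the place of top dimensionality and lets us rule out coarse medians.

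\section{Background}\label{sec:background}

Our references for Coxeter groups and buildings are \cite{Hum,AB,Dav}.

\paragraph{Coxeter groups.}
Fix a Coxeter system $(W,S)$ with $S$ finite. A subset $J\subset S$ is \define{spherical} if $W_J=\langle J\rangle$ is finite. We write $J^\perp$ for the set of elements of $S\setminus J$ that commute with all of $J$, and we put $J^+=J\cup J^\perp$. The union of the non-spherical irreducible components of $J$ is denoted $J_{\mathrm{ess}}$, and $J$ is \define{essential} if $J=J_{\mathrm{ess}}\neq\emptyset$.

The group $W$ acts on the vector space with basis $\{\alpha_s\}_{s\in S}$, preserving the form $\ip{\alpha_s}{\alpha_t}=-\cos(\pi/m_{st})$. The \define{support} of a vector is the set of $s$ at which its coefficient is nonzero, and its \define{height} is the sum of its coefficients. The \define{roots} are the vectors $w\alpha_s$. Each root is positive or negative, and $s$ permutes the positive roots other than $\alpha_s$.

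The chambers of the Coxeter complex $\Sigma$ are the elements of $W$, and its \define{residues} of type $J$ are the cosets $wW_J$. We identify a root $\alpha$ with the half-space $\{w : w^{-1}\alpha>0\}$. A \define{wall} is a pair of opposite roots, and a gallery is minimal if and only if it crosses no wall twice. A wall \define{cuts} a residue if it separates two of its chambers. The wall of $\alpha$ cuts $W_J$ if and only if $\supp\alpha\subset J$. Two walls \define{cross} if all four intersections of their half-spaces are nonempty. A \define{chain} is a sequence of walls having roots $\alpha_1\subsetneq\dots\subsetneq\alpha_k$. We use three facts from \cite{BH,NR}.
\begin{itemize}
\item[(C1)] The walls of $\alpha$ and $\beta$ cross if and only if $|\ip\alpha\beta|<1$. If $\alpha\subset\beta$, then $\ip\alpha\beta\ge1$.
\item[(C2)] Only finitely many numbers in $(-1,1)$ are inner products of roots. We fix an integer $N\ge1$ bounding how many there are.
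\item[(C3)] Families of pairwise crossing walls have bounded size. By Ramsey's theorem, any large enough set of walls separating two given chambers therefore contains a chain of prescribed length.
\end{itemize}
Every positive root $\beta$ has $\ip\beta{\alpha_s}>0$ for some $s$, and by (C2) applying $s$ lowers its height by a definite amount. Hence only finitely many positive roots lie below any given height.

\paragraph{Buildings.}
We regard a building $\Delta$ as its set of chambers with the gallery metric $d$, or as the corresponding graph. A gallery is minimal if and only if its type is a reduced word. Any two chambers lie in an apartment, which is a copy of $\Sigma$. Apartments and residues are convex. If an apartment meets a residue, the intersection is an apartment of that residue. For each chamber $c$ of an apartment $\Sigma$ there is a type-preserving \define{retraction} $\Delta\to\Sigma$ \define{centered at} $c$, which is an isomorphism on every apartment containing $c$. The Davis realization of $\Delta$ is CAT(0) and is quasi-isometric to $\Delta$.

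A residue $R$ of type $J$ lies in a unique residue $R^+$ of type $J^+$, and $R^+$ is the product of $R$ with a building of type $J^\perp$. There is a $1$--Lipschitz \define{gate map} $\proj_R\colon\Delta\to R$ with
\[ d(x,z)=d(x,\proj_Rx)+d(\proj_Rx,z)\qquad\text{for all } z\in R. \]
If $R'\subset R$, then $\proj_{R'}=\proj_{R'}\circ\proj_R$. In $\Sigma$, a wall that separates $x$ from $\proj_Rx$ separates $x$ from all of $R$. A convex set that contains $x$ and meets $R$ also contains $\proj_Rx$. Induction then gives the \define{Helly property}: finitely many pairwise intersecting residues have a common chamber.

\paragraph{Hyperbolicity.}
We use the following criterion.

\begin{lemma}[Masur--Schleimer \cite{MS}, Bowditch \cite{Bow14}]\label{lem:guess}
Let $X$ be a connected graph. Suppose that each pair of vertices $x,y$ lies in a connected subgraph $L(x,y)$, that $\diam L(x,y)\le h_0$ when $d(x,y)\le1$, and that $L(x,y)$ lies in the $h_0$--neighborhood of $L(x,z)\cup L(z,y)$ for all $z$. Then $X$ is hyperbolic, and $L(x,y)$ is at bounded Hausdorff distance from each geodesic joining $x$ to $y$. The constants depend only on $h_0$.
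\end{lemma}

\paragraph{Hierarchically hyperbolic spaces.}
A \define{hierarchically hyperbolic structure} \cite{BHS2} on a quasigeodesic space $X$ consists of a set $\dom$ of \define{domains}, uniformly hyperbolic spaces $\C U$ for $U\in\dom$, and projections $\pi_U\colon X\to\C U$ that are uniformly coarsely Lipschitz and coarsely onto. We write $d_U$ for distance in $\C U$ and suppress $\pi_U$ from its arguments. The following must hold for some constant $E$.
\begin{itemize}
\item[(H1)] \emph{Relations.} There is a partial order $\nest$ on $\dom$, called nesting, with a unique maximal element and with totally ordered subsets of bounded size. Proper nesting is written $\pnest$. There is a symmetric relation $\perp$, called orthogonality, which holds only between incomparable domains, and $V\nest U\perp T$ implies $V\perp T$. Domains that are neither comparable nor orthogonal are transverse, written $U\pitchfork V$.
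\item[(H2)] \emph{Containers.} If $U\nest T$ and some $V\nest T$ is orthogonal to $U$, then all such $V$ are nested in a single $T'\pnest T$.
\item[(H3)] \emph{Relative projections.} If $V\pnest U$ or $V\pitchfork U$, there is a set $\rho^V_U\subset\C U$ of diameter at most $E$. If $V\nest V'$, then $d_U(\rho^V_U,\rho^{V'}_U)\le E$ whenever both sets are defined. If $V\pnest U$, there is also a map $\rho^U_V$ from $\C U$ to subsets of $\C V$.
\item[(H4)] \emph{Consistency.} Let $x\in X$. If $U\pitchfork V$, then $\min\{d_U(x,\rho^V_U),d_V(x,\rho^U_V)\}\le E$. If $V\pnest U$, then $\min\{d_U(x,\rho^V_U),\diam(\pi_Vx\cup\rho^U_V\pi_Ux)\}\le E$.
\item[(H5)] \emph{Bounded geodesic image.} If $V\pnest U$, each geodesic of $\C U$ either comes within $E$ of $\rho^V_U$ or has $\rho^U_V$--image of diameter at most $E$.
\item[(H6)] \emph{Large links.} Given $U$ and $x,y$, put $\ell=E\,d_U(x,y)+E$. There are at most $\ell$ domains $T_i\pnest U$, with $d_U(x,\rho^{T_i}_U)\le\ell$, such that every $V\pnest U$ with $d_V(x,y)\ge E$ is nested in some $T_i$.
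\item[(H7)] \emph{Partial realization.} Given pairwise orthogonal $V_j$ and points $p_j\in\pi_{V_j}(X)$, some $x$ satisfies $d_{V_j}(x,p_j)\le E$ for all $j$, and $d_U(x,\rho^{V_j}_U)\le E$ whenever $V_j\pnest U$ or $V_j\pitchfork U$.
\item[(H8)] \emph{Uniqueness.} For each $k$, any two sufficiently distant points $x,y$ have $d_U(x,y)\ge k$ for some $U$.
\end{itemize}
In a \define{relatively} hierarchically hyperbolic structure, the spaces attached to $\nest$--minimal domains may be arbitrary geodesic spaces.

\paragraph{Median spaces.}
A hierarchically hyperbolic space is coarse median of finite rank \cite[\S7]{BHS2}. We use coarse medians only through two results of Bowditch \cite{Bow18}.
\begin{itemize}
\item[(M1)] Every asymptotic cone of a geodesic coarse median space of finite rank is bi-Lipschitz equivalent to a complete geodesic median metric space.
\item[(M2)] Every finite subset of a complete geodesic median metric space $M$ lies in a median subalgebra that is isometric to a finite CAT(0) cube complex, with the $\ell^1$ metric for some choice of edge lengths.
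\end{itemize}
We call a subalgebra as in (M2) a \define{cube complex in} $M$. Each of its cells is a product of geodesic arcs, and the median convex hull of the cell is the product of the median intervals spanned by those arcs.

\section{Height minimizers}\label{sec:minimizers}

Throughout this section we work in the Coxeter complex $\Sigma$. Our aim is to understand which walls can cross a chain that is spread across a whole residue.

\begin{definition}[Filling]
A chain of at least two walls \define{fills} a residue $R$ if each of its walls cuts $R$ and no proper subresidue of $R$ is cut by two of them.
\end{definition}

Subchains with at least two walls again fill $R$. If $R=W_J$ and $\alpha,\beta$ are roots of two walls in the chain, then
\begin{equation}\label{eq:fill}
\supp(w\alpha)\cup\supp(w\beta)=J\qquad\text{for all } w\in W_J.
\end{equation}
The set $J$ is irreducible and non-spherical, because the reflections in $\alpha$ and $\beta$ generate an infinite group and so lie in a single irreducible factor of $W_J$.

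Our first lemma says that the difference of nested roots lies in the imaginary cone; compare Dyer \cite{Dyer} and Fu \cite{Fu}. We include the proof.

\begin{lemma}[Minimizers exist]\label{lem:min}
Let $\alpha\subsetneq\beta$ be roots supported in $J$, and set $\eta=\beta-\alpha$.
\begin{enumerate}
\item For every $w\in W$, the vector $w\eta$ has nonnegative coefficients and has support $\supp(w\alpha)\cup\supp(w\beta)$.
\item There is $w\in W_J$ with $\ip{w\eta}{\alpha_s}\le0$ for all $s\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c=\ip\alpha\beta\ge1$, and let $G\le W_J$ be generated by the reflections in $\alpha$ and $\beta$. Fix a chamber in $\beta\setminus\alpha$, and choose $g\in G$ so that the chamber $g^{-1}$ is as close to it as possible. Neither wall separates these two chambers, since reflecting in a separating wall would bring $g^{-1}$ closer. Thus $\beta_1=g\beta$ and $\beta_2=-g\alpha$ are positive. Their reflections generate $G$, and $\eta=g^{-1}(\beta_1+\beta_2)$.

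On vectors $a\beta_1+b\beta_2$, these two reflections act by
\[ (a,b)\mapsto(2cb-a,\,b)\qquad\text{and}\qquad(a,b)\mapsto(a,\,2ca-b). \]
If we apply them alternately, starting from $(1,1)$, each step replaces a smallest coordinate by a number at least as large as the other. Hence $\eta=a\beta_1+b\beta_2$ with $a,b\ge1$. The pairs $\beta_1,\beta_2$ and $\alpha,\beta$ span the same plane, so this proves (1) for $w=1$. The general case follows on replacing $\alpha,\beta$ by $w\alpha,w\beta$.

For (2), consider those $w\in W_J$ for which $w\beta$ and $-w\alpha$ are both positive, such as $w=g$. Choose one minimizing the height of $w\eta$. This is possible because there are finitely many positive roots below any height. Suppose that $\ip{w\eta}{\alpha_s}>0$. Then $s\in J$, by (1). Since $\ip\eta\beta=\ip\eta{-\alpha}=1-c\le0$, the root $\alpha_s$ is neither $w\beta$ nor $-w\alpha$. Therefore $sw\beta$ and $-sw\alpha$ are positive, while $sw\eta$ has smaller height than $w\eta$. This is a contradiction.
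\end{proof}

\begin{lemma}[Crossing a filling chain]\label{lem:commute}
Suppose that a chain of $N+1$ walls fills $R$. Then any wall that crosses every wall of the chain cuts $R^+$.
\end{lemma}

\begin{proof}
We may take $R=W_J$. Let $\xi$ be the positive root of the crossing wall. We must show that $\supp\xi\subset J^+$, so we may assume $\supp\xi\not\subset J$. By (C1) and (C2), two roots $\alpha\subsetneq\beta$ of the chain have the same inner product with $\xi$. Thus $\ip\xi\eta=0$ for $\eta=\beta-\alpha$.

Elements of $W_J$ do not change coefficients outside $J$, so every root in $W_J\xi$ is positive. Choose $u\in W_J$ minimizing the height of $u\xi$. Then $\ip{u\xi}{\alpha_s}\le0$ for all $s\in J$. By Lemma \ref{lem:min}(1) and \eqref{eq:fill}, the vector $u\eta$ is a combination of all the $\alpha_s$, $s\in J$, with positive coefficients. Since $\ip{u\xi}{u\eta}=0$, we get $\ip{u\xi}{\alpha_s}=0$ for all $s\in J$. Hence $W_J$ fixes $u\xi$, and $\xi=u\xi$ is orthogonal to every vector supported in $J$.

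Now let $\zeta=w\eta$ be given by Lemma \ref{lem:min}(2). We have $\ip\zeta{\alpha_t}\le0$ for all $t\in S$. As $\supp\zeta=J$, the inequality is strict for $t\notin J^+$. Since $\xi$ is positive and $\ip\xi\zeta=0$, no such $t$ lies in $\supp\xi$.
\end{proof}

The next lemma is the point at which affine types must be excluded.

\begin{lemma}[Few walls cross a filling pair]\label{lem:few}
Suppose that $S$ is not higher affine and that a chain of two walls fills $\Sigma$. Then any chain whose walls all cross both of them has at most $N^2$ walls.
\end{lemma}

\begin{proof}
The set $S$ is irreducible and non-spherical. If $|S|=2$, then no two walls cross, so assume $|S|\ge3$. Let $\xi_1,\xi_2$ be roots of the filling pair. A longer chain would contain roots $\alpha\subsetneq\beta$ for which $\eta=\beta-\alpha$ is orthogonal to both $\xi_1$ and $\xi_2$. Take $\zeta=w\eta$ as in Lemma \ref{lem:min}(2). The coefficients of each $w\xi_i$ have a constant sign, so $\ip\zeta{\alpha_s}=0$ for every $s$ in $\supp(w\xi_1)\cup\supp(w\xi_2)=S$. Thus the radical of the form contains a nonzero vector with nonnegative coefficients. By the Perron--Frobenius theorem the form is positive semidefinite and degenerate. Hence $S$ is affine, contrary to hypothesis.
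\end{proof}

\section{The progress of minimal galleries}\label{sec:progress}

We now use filling chains to measure distance in $\C\Delta$. The first two lemmas, which take place in $\Sigma$, produce such chains and locate the galleries that cross them.

\begin{lemma}[Filling chains exist]\label{lem:exist}
For each $k\ge2$, any sufficiently large set of walls separating two given chambers contains a chain of $k$ walls that fills some residue. The required size depends only on $k$ and $(W,S)$.
\end{lemma}

\begin{proof}
By (C3) it suffices to show that a chain $A_0,\dots,A_{k^r}$ of walls cutting a residue $R$ of rank at most $r$ has such a subchain. We induct on $r$, the case $r=0$ being vacuous. If the walls $A_{jk^{r-1}}$, $0\le j\le k$, fill $R$, we are done. Otherwise two of them cut a proper subresidue. That subresidue is then cut by all the walls between these two, and so by at least $k^{r-1}+1$ walls of the chain.
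\end{proof}

\begin{lemma}[Trapped galleries]\label{lem:trap}
Let $z$ be a chamber of a minimal gallery $\gamma$. Suppose that the parts of $\gamma$ before and after $z$ each cross a chain of $N+1$ walls filling $R$. Then $z\in R^+$.
\end{lemma}

\begin{proof}
If not, some wall $H$ separates $z$ from $R^+$. Since $\gamma$ crosses $H$ at most once, one of its two parts stays on the side of $z$. Each wall in the chain crossed by that part separates two chambers on this side of $H$. It also separates two chambers of $R$, which lie on the other side. So each of these walls crosses $H$. By Lemma \ref{lem:commute}, $H$ cuts $R^+$, a contradiction.
\end{proof}

Let $\Delta$ be a building of any essential type. A retraction onto an apartment $\Sigma$ takes residues into residues of the same type, so it is $1$--Lipschitz as a map $\C\Delta\to\C\Sigma$. Therefore $\C\Sigma$ is isometrically embedded in $\C\Delta$, and the retraction centered at $c$ preserves $d_\C$--distance from $c$. Each block of a gallery $\gamma$ lies in a proper residue, so $\gamma$ has diameter at most $b(\gamma)$ in $\C\Delta$. For minimal galleries there is a converse.

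\begin{proposition}[Definite progress]\label{prop:progress}
Suppose that $S$ is irreducible and non-spherical, and let $k\ge2$.
\begin{enumerate}
\item If $x,y\in\Sigma$ are separated by a chain of $k$ walls filling $\Sigma$, then $d_\C(x,y)\ge k$.
\item There is $m(k)$ such that every minimal gallery in $\Sigma$ with at least $m(k)$ blocks crosses a chain of $k$ walls filling $\Sigma$. In particular, such a chain separates $x$ from $y$ whenever $d_\C(x,y)\ge m(k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The ends of an edge of $\C\Sigma$ lie in a proper residue, so at most one wall of a filling chain separates them. This gives (1).

For (2) we may assume $k\ge2N+2$. Choose one wall crossed in every third block. Two consecutive blocks together are full, so a full subgallery lies between any two of the chosen crossings. If there are enough blocks, Lemma \ref{lem:exist} gives $k$ of the chosen walls that fill a residue $R$, say of type $J$. By Lemma \ref{lem:trap}, the gallery lies in $R^+$ between the $(N+1)$st and $(N+2)$nd of these walls. Hence $J^+=S$. Since $S$ is irreducible, $J=S$ and $R=\Sigma$.
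\end{proof}

From now on we take $m(k)$ large enough to serve for every irreducible non-spherical subsystem $(W_J,J)$. The first step of the next proof follows the pattern of Genevois's argument with well-separated hyperplanes \cite{Gen}. Retractions were used to carry contraction from apartments to buildings by Caprace and Fujiwara \cite{CF}.

\begin{proof}[Proof of Theorem \ref{th:hyperbolic}]
We begin with $\C\Sigma$. Let $L(x,y)$ be the union of the minimal galleries from $x$ to $y$. If $x$ and $y$ lie in a proper residue, then so does $L(x,y)$. To apply Lemma \ref{lem:guess}, it remains to take a chamber $c$ on a minimal gallery $\gamma$ from $x$ to $y$, and any chamber $z$, and to show that $c$ is close to $L(x,z)\cup L(z,y)$.

If the part of $\gamma$ after $c$ has fewer than $m(7)$ blocks, then $d_\C(c,y)<m(7)$. Otherwise let $\gamma_0$ consist of the first $m(7)$ blocks of that part. It crosses a chain $A_1,\dots,A_7$ that fills $\Sigma$. According to the side of $A_4$ on which $z$ lies, either $A_1,\dots,A_4$ separate $x$ from $z$, or $A_4,\dots,A_7$ separate $z$ from $y$. Call these four walls $B_1,\dots,B_4$, and let $\gamma'$ be a minimal gallery from $x$ to $z$, or from $z$ to $y$, that crosses them. Choose chambers $e\in\gamma_0$ and $e'\in\gamma'$ between $B_2$ and $B_3$.

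Let $H$ be a wall that separates $e$ from $e'$ and is not crossed by $\gamma_0$. Then $\gamma_0$ lies on one side of $H$, and the part of $\gamma'$ either before or after $e'$ lies on the other. Hence $H$ crosses both $B_1$ and $B_2$, or both $B_3$ and $B_4$. Now consider a chain that fills $\Sigma$ and separates $e$ from $e'$. By Proposition \ref{prop:progress}(1), $\gamma_0$ crosses at most $m(7)$ of its walls, and by Lemma \ref{lem:few} there are at most $2N^2$ others. Proposition \ref{prop:progress}(2) therefore bounds $d_\C(e,e')$, and so $d_\C(c,e')$. We conclude that $\C\Sigma$ is hyperbolic and that its geodesics are uniformly close to minimal galleries.

We now pass to $\C\Delta$. Write $(\cdot\,|\,\cdot)_c$ for the Gromov product, and let $\delta_0$ be the constant in the four-point condition for $\C\Sigma$. For each pair $x,y$, choose an apartment containing them and a geodesic $[x,y]$ of $\C\Delta$ inside it. Let $c$ be a vertex of $[x,y]$. The retraction onto this apartment centered at $c$ fixes $x$ and $y$, and it does not decrease Gromov products based at $c$. Hence
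\begin{equation}\label{eq:four}
\min\{(x|z)_c,\ (y|z)_c\}\le\delta_0\qquad\text{for all } z\in\Delta.
\end{equation}
Given $z$, apply \eqref{eq:four} at a vertex $c$ whose distance from $x$ is within $\frac12$ of $(y|z)_x$. Either alternative yields
\begin{equation}\label{eq:near}
d_\C(z,[x,y])\le(x|y)_z+2\delta_0+1.
\end{equation}
Together, \eqref{eq:four} and \eqref{eq:near} place every vertex of $[x,y]$ within $3\delta_0+1$ of $[x,z]\cup[z,y]$. By Lemma \ref{lem:guess}, $\C\Delta$ is hyperbolic. Every minimal gallery lies in an apartment, so we also obtain the constant $h$, which we take to be a positive integer.

Finally, each chamber $z$ of a minimal gallery $\gamma$ from $x$ to $y$ now satisfies
\[ d_\C(x,y)\ge d_\C(x,z)+d_\C(z,y)-2h. \]
Put $q=\lfloor b(\gamma)/m(2h+1)\rfloor$. If $q\ge1$, divide $\gamma$ into $q$ subgalleries, each consisting of at least $m(2h+1)$ blocks. By Proposition \ref{prop:progress}, the ends of each are at distance at least $2h+1$. Induction gives $d_\C(x,y)\ge q$, which is the required bound on $b(\gamma)$.
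\end{proof}

\section{Domains and their projections}\label{sec:domains}

In this section and the next, $\Delta$ is an arbitrary building of type $(W,S)$. We assume that $W$ is infinite, since otherwise $\Delta$ is bounded.

\begin{definition}[Domains]
A \define{domain} is a pair $U=(J,P_U)$, where $J\subset S$ is essential and $P_U$ is a residue of type $J^+$. We call $J$ the \define{type} and $P_U$ the \define{product region} of $U$. The set of domains is denoted $\dom$. For domains $U$ and $V$ of types $J$ and $K$ with $P_U\cap P_V\neq\emptyset$, we declare
\[ V\nest U\ \text{ if } K\subset J,\qquad\text{and}\qquad V\perp U\ \text{ if } K\subset J^\perp. \]
All pairs that are not related in one of these ways are transverse.
\end{definition}

Write $P_U=F_U\times F_U^\perp$, where the factors have types $J$ and $J^\perp$. We set $\C U=\C F_U$, and let $\pi_U$ be $\proj_{P_U}$ followed by projection to $F_U$. Each $J$--residue $R\subset P_U$ is a copy of $F_U$, and under this identification $\pi_U=\proj_R$. In particular, $\pi_U$ is $1$--Lipschitz and is onto the vertices of $\C U$.

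There are three possibilities for $\C U$. If $J$ is reducible, then $\C U$ has diameter at most $2$. If $J$ is higher affine, then its proper subsets are spherical, so $U$ is $\nest$--minimal and $\C U$ is uniformly quasi-isometric to $F_U$. In all other cases Theorem \ref{th:hyperbolic} applies to $\C U$.

The following lemma allows us to study large projections inside a single apartment.

\begin{lemma}[Large projections are visible]\label{lem:visible}
Set $D=\max\{3,m(N+1)\}$. Let $U$ be a domain of type $J$, and suppose that $d_U(x,y)\ge D$. Then $J$ is irreducible, and some minimal gallery from $x$ to $y$ passes through both $x'=\proj_{P_U}x$ and $y'=\proj_{P_U}y$.

If also $d_U(x,y)\ge m(k)$, then in every apartment $\Sigma$ containing $x$ and $y$ these chambers are separated by a chain of $k$ walls that fills a $J$--residue of $\Sigma\cap P_U$.
\end{lemma}

\begin{proof}
The type $J$ is irreducible because $D\ge3$. Concatenate minimal galleries from $x$ to $x'$, from $x'$ to $y'$, and from $y'$ to $y$. We must show that the type of this gallery is reduced. Consider the gallery of the same type in the Coxeter complex, with corresponding chambers $\bar x,\bar x',\bar y',\bar y$, placed so that $\bar x'=1$. By the gate property in $\Delta$, the type of the first leg remains reduced when it is followed by any reduced word in $J^+$. Thus $\bar x'$ is the gate of $\bar x$ in $W_{J^+}$, and likewise $\bar y'$ is the gate of $\bar y$. So the walls crossed by the two outer legs do not cut $W_{J^+}$, whereas those crossed by the middle leg do.

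Write $\bar y'=uv$ with $u\in W_J$ and $v\in W_{J^\perp}$. The distance from $1$ to $u$ in $\C W_J$ is $d_U(x,y)$. By Proposition \ref{prop:progress}, a chain of $N+1$ walls filling $W_J$ separates $1$ from $u$. These walls also separate $\bar x'$ from $\bar y'$, and hence $\bar x$ from $\bar y$.

Suppose that a wall $H$ is crossed by both outer legs. Then $\bar x$ and $\bar y$ lie on one side of $H$, and $W_{J^+}$ lies on the other. Each wall of the chain separates chambers on both sides of $H$, and so it crosses $H$. This contradicts Lemma \ref{lem:commute}. Thus no wall is crossed twice, and the type is reduced.

An apartment containing $x$ and $y$ contains this minimal gallery, so it can be identified with the Coxeter complex above. Applying Proposition \ref{prop:progress} with $k$ in place of $N+1$ gives the last assertion.
\end{proof}

\begin{lemma}[Bounded projections]\label{lem:bounded}
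If $V\pnest U$ or $V\pitchfork U$, then $\pi_U(P_V)$ has diameter less than $D$.
\end{lemma}

\begin{proof}
Let $J$ and $K$ be the types of $U$ and $V$, and suppose that $x,y\in P_V$ have $d_U(x,y)\ge D$. By Lemma \ref{lem:visible} and convexity, their gates $x',y'\in P_U$ lie in $P_V$. A minimal gallery from $x'$ to $y'$ involves every element of $J$, since $d_U(x',y')>1$. Hence $J\subset K^+$. As $J$ is irreducible, it lies in $K$ or in $K^\perp$. Thus $U\nest V$ or $U\perp V$, contrary to hypothesis.
\end{proof}

\section{Assembling the hierarchy}\label{sec:hierarchy}

We are ready to verify the axioms. When $V\pnest U$ or $V\pitchfork U$, we set $\rho^V_U=\pi_U(P_V)$.

To define the downward maps, let $V\nest U$ have types $K\subset J$. Since $J^\perp\subset K^\perp$, the region $P_V$ contains a $J^\perp$--residue of $P_U$. Therefore
\begin{equation}\label{eq:meets}
P_V\text{ meets every $J$--residue } R\subset P_U.
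\end{equation}
So $R$ contains a $K$--residue of $P_V$, and $\pi_V=\pi_V\circ\proj_R$. This gives a map $\rho^U_V$ on the vertices of $\C U$ with $\rho^U_V\circ\pi_U=\pi_V$. We extend it over each open edge by using the value at one endpoint.

\begin{proposition}\label{prop:relative}
These data form a relatively hierarchically hyperbolic structure on $\Delta$, with constants depending only on $(W,S)$.
\end{proposition}

\begin{proof}
Throughout the proof, domains named $U$, $V$ and $T$ have types $J$, $K$ and $L$.

\emph{Relations.} Suppose that $V\nest U$, and that $U\nest T$ or $U\perp T$. Then $J\subset L^+$, so $P_T$ contains a $J$--residue of $P_U$. By \eqref{eq:meets} it meets $P_V$, and we get $V\nest T$ or $V\perp T$ respectively. The rest of (H1) is immediate, the maximal domain being $(S_{\mathrm{ess}},\Delta)$.

\emph{Containers.} Let $U\nest T$ be as in (H2), and put $L'=(L\cap J^\perp)_{\mathrm{ess}}$. The residue $P_U\cap P_T$ has type contained in $J\cup L^\perp\cup(L\cap J^\perp)$, which lies in $(L')^+$. So there is a domain $T'\pnest T$ of type $L'$ with $P_U\cap P_T\subset P_{T'}$. If $V\nest T$ and $V\perp U$, then $K\subset L'$, and $P_V$ meets $P_U\cap P_T$ by the Helly property. Hence $V\nest T'$.

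\emph{Relative projections.} The diameter bound is Lemma \ref{lem:bounded}. If $V\nest V'$, then $P_V$ meets $P_{V'}$, and so $\rho^V_U$ meets $\rho^{V'}_U$.

\emph{Consistency.} The nested case holds because $\rho^U_V\circ\pi_U=\pi_V$. Suppose that $U\pitchfork V$ and $d_U(x,\rho^V_U)\ge D$, and let $y=\proj_{P_V}x$. By Lemma \ref{lem:visible}, a minimal gallery from $x$ to $y$ contains a chamber $z\in P_U$. Every chamber of this gallery has gate $y$ in $P_V$. Therefore $\pi_Vx=\pi_Vz\in\rho^U_V$.

\emph{Bounded geodesic image.} Let $V\pnest U$. If $J$ is reducible, there is nothing to prove. Otherwise $U$ is irreducible and not minimal, so Theorem \ref{th:hyperbolic} applies. Identify $F_U$ with a $J$--residue $R\subset P_U$. Suppose that $x,y\in R$ lie on a geodesic of $\C U$ and that $d_V(x,y)\ge D$. By Lemma \ref{lem:visible}, a minimal gallery from $x$ to $y$ meets $P_V$. This gallery lies in $R$, so the geodesic comes within $h$ of $\rho^V_U$.

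\emph{Large links.} If $J$ is reducible, we take for the $T_i$ the \define{components} of $U$. These are the domains whose types are the irreducible components of $J$ and whose product regions contain $P_U$. Every $V\pnest U$ with $d_V(x,y)\ge3$ has irreducible type and is nested in one of them. If $U$ is minimal, the axiom is vacuous.

In the remaining case Theorem \ref{th:hyperbolic} applies to $U$. We may replace $x$ and $y$ by their gates in a $J$--residue $R\subset P_U$. Join them by a minimal gallery $\gamma$, and let $\gamma_1,\dots,\gamma_b$ be its blocks as a gallery of the building $R$. Then $b\le\lambda d_U(x,y)+\lambda$. Let $L_i\subsetneq J$ be the set of generators occurring in $\gamma_i$. Whenever $L_i$ is non-spherical, let $T_i\pnest U$ be the domain of type $(L_i)_{\mathrm{ess}}$ whose product region contains $\gamma_i$. Note that $d_U(x,\rho^{T_i}_U)\le b$.

Suppose that $V\pnest U$ and $d_V(x,y)\ge\max\{D,m(2N+5)\}$. Fix an apartment $\Sigma$ containing $\gamma$. By Lemma \ref{lem:visible}, $\gamma$ crosses a chain of $2N+5$ walls that fills a $K$--residue $R_V$ of $\Sigma\cap P_V$. By Lemma \ref{lem:trap}, a subgallery $\gamma'\subset P_V$ crosses the middle three of these walls. Since $J$ is irreducible and $K\subsetneq J$, we have $J\not\subset K^+$, and so $\gamma'$ is not full in $R$. A block together with the following step is full. Hence the steps of $\gamma'$ lie in at most two blocks, and a subgallery $\gamma''$ of some $\gamma'\cap\gamma_i$ crosses two walls of the chain.

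The projection of $\gamma''$ to $R_V$ crosses the same two walls, and its type is obtained by deleting the letters in $K^\perp$. As these walls fill $R_V$, every element of $K$ occurs in $\gamma''$. Thus $K\subset(L_i)_{\mathrm{ess}}$. Since $\gamma''\subset P_V\cap P_{T_i}$, we conclude that $V\nest T_i$.

\emph{Partial realization.} Let the $V_j$ be pairwise orthogonal, with types $K_j$. By the Helly property their product regions share a chamber. The residue of type $\bigcup_jK_j$ at that chamber lies in every $P_{V_j}$ and is the product of the $F_{V_j}$. Choose $x$ in it with the prescribed coordinates. Since $x\in P_{V_j}$, we have $\pi_Ux\in\rho^{V_j}_U$ whenever $V_j\pnest U$ or $V_j\pitchfork U$.

\emph{Uniqueness.} Let $k\ge2$, and take an apartment containing $x$ and $y$. If $d(x,y)$ is large, Lemma \ref{lem:exist} gives a chain of $k$ walls that separates $x$ from $y$ and fills a residue $R$ of the apartment. These walls also separate $\proj_Rx$ from $\proj_Ry$. Let $U$ be the domain that has the same type as $R$ and satisfies $R\subset P_U$. Then $d_U(x,y)\ge k$ by Proposition \ref{prop:progress}(1).
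\end{proof}

It remains to break thin affine domains into lines.

\begin{proof}[Proof of Theorem \ref{th:structure}]
The structure of Proposition \ref{prop:relative} is defined in terms of residues and gates, so it is invariant under type-preserving automorphisms. Its spaces were described in \S\ref{sec:domains}. This proves the first part.

Now suppose that all higher affine residues are thin. For each domain $U$ of higher affine type $J$, fix a uniform quasi-isometry $\C U\to\R^{|J|-1}$. An \define{atom} is either a pair $(U,i)$ with $U$ higher affine and $1\le i<|J|$, or a domain of any other irreducible type. The space of $(U,i)$ is $\R$, and its projection is the $i$th coordinate of $\pi_U$. The other atoms keep their spaces. Distinct atoms over the same domain are declared orthogonal. Atoms over different domains inherit their relation from $\dom$.

Let $\dom'$ consist of the nonempty families $\mathbf U$ of pairwise orthogonal atoms. We put $\mathbf V\nest\mathbf U$ if each atom of $\mathbf V$ is nested in an atom of $\mathbf U$, and $\mathbf V\perp\mathbf U$ if each atom of $\mathbf V$ is orthogonal to each atom of $\mathbf U$. A family with more than one atom has a point as its space. By the Helly property, the domains underlying the atoms of $\mathbf U$ are the components of a single domain $|\mathbf U|\in\dom$. We set $\rho^{\mathbf V}_{\mathbf U}=\pi_{\mathbf U}(P_{|\mathbf V|})$. Downward maps between atoms are induced by the previous ones, and the remaining downward maps are arbitrary.

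Axiom (H1) is inherited, since boundedly many families lie over each domain. For (H2), let $\mathbf U\nest\mathbf T$. A maximal atom that is nested in $\mathbf T$ and orthogonal to $\mathbf U$ lies over a component of $|\mathbf U|$, or over a component of the container $T'$ constructed above for $|\mathbf U|\nest|\mathbf T|$. These maximal atoms are therefore pairwise orthogonal, and they form the required container.

For (H3), suppose that an atom $A$ is neither nested in nor orthogonal to $\mathbf V$. Then some atom of $\mathbf V$ lies over a domain that is properly nested in, or transverse to, the domain of $A$. The product region of that domain contains $P_{|\mathbf V|}$, so Lemma \ref{lem:bounded} bounds $\rho^{\mathbf V}_A$. The rest of (H3) holds because nested families have intersecting product regions.

Axioms (H4) and (H5) are trivial if either space is a point, and for two atoms they follow from Proposition \ref{prop:relative}. In (H6), a family with several atoms uses those atoms as the $T_i$. A single atom uses the previous domains $T_i$, each taken with all the atoms over its components. The proof of (H7) is unchanged, except that the prescribed coordinates in an affine factor are realized simultaneously, up to bounded error. Finally, (H8) holds because distant points of $\R^{|J|-1}$ are distant in some coordinate. All the spaces are now uniformly hyperbolic.
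\end{proof}

\section{Branching flats}\label{sec:flats}

We turn to the obstruction. As in Haettel's proof of Theorem \ref{th:haettel}, the aim is to find too many walls through one point of a median cube. The cubulation of flats is modeled on Bowditch's treatment of the top-dimensional case \cite{Bow18}.

\begin{proposition}\label{prop:obstruction}
If $\Delta$ is thick and $S$ has a higher affine subset, then $\Delta$ is not a coarse median space of finite rank.
\end{proposition}

We set up notation for the proof. Let $J_1$ be higher affine. Extend it to a maximal family $J_1,\dots,J_r$ of minimal non-spherical subsets with $J_i\subset J_j^\perp$ for $i\ne j$, and put $J=\bigcup_iJ_i$. By maximality, $J^\perp$ is spherical. Fix a chamber $c$, and let $U_i$ be the domain of type $J_i$ with $c\in P_{U_i}$. The $J$--residue at $c$ is $R=\prod_iF_{U_i}$. Since $J_i$ is minimal, $F_{U_i}$ is quasi-isometric to $\C U_i$. By Theorem \ref{th:hyperbolic}, each $F_{U_i}$ is therefore affine or hyperbolic.

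The intersection of the $P_{U_i}$ is $R^+$, which lies within bounded distance of $R$. Composing the gate maps to the $P_{U_i}$ sends any chamber $x$ into this intersection. As gate maps are $1$--Lipschitz, we get
\begin{equation}\label{eq:sum}
d(x,R^+)\le\sum_id(x,P_{U_i}).
\end{equation}

Let $M$ be an asymptotic cone of $\Delta$ based at $c$. It is bi-Lipschitz equivalent to a CAT(0) space. Let $B=\prod_iB_i\subset M$ be the limit of $R$, and let $\pi=(\pi_1,\dots,\pi_r)\colon M\to B$ be the limit of $\proj_R$. By Lemma \ref{lem:visible}, $d(x,y)<d(x,P_{U_i})$ implies $d_{U_i}(x,y)<D$. Together with \eqref{eq:sum}, this shows that
\begin{equation}\label{eq:constant}
\text{each point of $M\setminus B$ has a neighborhood on which some $\pi_i$ is constant.}
\end{equation}

By a \define{flat} we mean a product $Q=\prod_iQ_i\subset B$, where $Q_i$ is a limit of apartments of $F_{U_i}$ if $J_i$ is affine, and is a line in the $\R$--tree $B_i$ otherwise. Such lines exist because infinite Coxeter groups contain bi-infinite geodesics. All flats are copies of the same Euclidean space $\R^n$, with $n\ge2$. Our next lemma is the full support property that appears in the theory of Morse quasiflats \cite{HKS}.

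\begin{lemma}[Flats cannot be bypassed]\label{lem:support}
For every flat $Q$ and every $p\in Q$, the map $H_{n-1}(Q\setminus p)\to H_{n-1}(M\setminus p)$ is injective.
\end{lemma}

\begin{proof}
For each $q\in Q$ there is a continuous retraction $r_q\colon B\to Q$ with $r_q^{-1}(q)=\{q\}$. In an affine factor, use the limit of retractions centered at chambers converging to $q_i$. In a tree factor, fold the tree onto $Q_i$ while preserving distance from $q_i$.

Suppose that a nontrivial cycle $\sigma$ of $Q\setminus p$ bounds a singular chain $\tau$ in $M\setminus p$. Let $Y$ be the compact image of $\tau$, and choose a closed ball $O\subset Q$ about $p$ that misses $Y$. For $q\in O$, the cycle $\sigma$ is nontrivial in $Q\setminus q$ and bounds $r_q\pi(\tau)$ in $Q$. Hence $q\in\pi(Y)$. So the compact set $Y\cap\pi^{-1}(O)$ maps onto $O$. This set misses $B$, because $\pi$ is the identity on $B$. By \eqref{eq:constant}, its image lies in finitely many proper affine subspaces of $Q$, a contradiction.
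\end{proof}

Assume from now on that $\Delta$ is coarse median of finite rank, and give $M$ the median metric provided by (M1). Convexity refers to this median.

\begin{lemma}[Flats are cubulated]\label{lem:cubes}
Let $p$ be a point common to finitely many flats. There is a cube complex $\Upsilon$ in $M$ such that, in each of these flats $Q$, some neighborhood of $p$ is covered by $n$--cells of $\Upsilon$ that are contained in $Q$. Moreover, every $n$--cell of $\Upsilon$ that is contained in a flat is convex in $M$.
\end{lemma}

\begin{proof}
In each of the flats $Q$, let $O_1\subset O_2\subset O_3$ be the Euclidean balls of radii $1,2,3$ about $p$, and triangulate $O_3$ with mesh $\epsilon$. By (M2), the vertices of all these triangulations lie in one cube complex $\Upsilon$. Subdivide it so that its cells have diameter at most $\epsilon$.

The convex hull in $\Upsilon$ of the vertices of a simplex is contractible. Its diameter is at most the sum of their pairwise distances. By induction on skeleta, there is a map $f\colon O_3\to\Upsilon$ that fixes the vertices and sends each simplex into this hull. Cellular approximation, moving points within cells, takes $f$ into the $n$--skeleton $\Upsilon^{(n)}$. The resulting map moves points by at most a fixed multiple of $\epsilon$. For small $\epsilon$, the CAT(0) geodesic homotopy from $f|_{\partial O_3}$ to the inclusion misses $O_2$. Lemma \ref{lem:support} then gives $O_2\subset f(O_3)\subset\Upsilon^{(n)}$.

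Let $C$ be an $n$--cell whose interior meets $O_1$. For small $\epsilon$ it misses $\partial O_2$. The interior of $C$ is open in $\Upsilon^{(n)}$, so by invariance of domain it meets $O_2$ in a subset that is both open and closed in it. Hence $C\subset Q$. The $(n-1)$--skeleton meets $Q$ in a nowhere dense set, so these finitely many closed cells cover $O_1$.

It remains to prove convexity. Let $C\subset Q$ be an $n$--cell. Its hull is the product of the intervals spanned by its edges. If $C$ is not convex, we may thus write $C=e\times C'$, where $e$ is an edge that is not the whole of the interval $I$ it spans. Choose a geodesic $e'\subset I$ with the same endpoints as $e$ that passes through a point of $I\setminus e$. Then $e'$ misses some interior point $q_1$ of $e$. Choose an interior point $q'$ of $C'$, and put $q=(q_1,q')$.

The interval $I$ is a retract of $M$ and so is contractible. Thus $e-e'=\partial\tau$ for a $2$--chain $\tau$ in $I$. The chain $e'\times C'-\tau\times\partial C'$ misses $q$ and has boundary $\partial C$. But $\partial C$ generates $H_{n-1}(Q\setminus q)$, which contradicts Lemma \ref{lem:support}.
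\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:obstruction}]
Fix a flat $Q$. By Lemma \ref{lem:cubes} it contains a convex $n$--cube $C$. Let $p$ be an interior point of $C$.

Since $J_1$ is higher affine, it contains $s,t$ with $3\le m_{st}<\infty$. In the apartments defining $Q_1$, choose $\{s,t\}$--residues converging to the first coordinate of $p$, and choose three walls cutting each of them. Passing to the limit and multiplying by the other $Q_i$, we obtain three distinct hyperplanes $L_1,L_2,L_3$ of $Q$. They contain a common affine subspace $Z\ni p$ of dimension $n-2$.

In a thick affine building, each wall of an apartment bounds a third half-apartment whose union with either half of the original is again an apartment. Taking limits, we find flats $Q^1,Q^2,Q^3$ such that $Q^j\cap Q$ is a closed half-space bounded by $L_j$.

Apply Lemma \ref{lem:cubes} at $p$ to the four flats $Q,Q^1,Q^2,Q^3$, and let $\Upsilon$ be the resulting complex. A point of $L_j$ near $p$ lies in a convex $n$--cell of $\Upsilon$ contained in $Q$. It cannot be interior to that cell, because it is a limit of points of $Q^j\setminus Q$, and these also lie in $\Upsilon^{(n)}$. So it lies in a proper face of the cell. Such a face is convex and has dimension less than $n$. Its intersection with $C$ is therefore a product of subintervals of the sides of $C$, at least one of which is a point. It follows that, near $p$, the set $L_1\cup L_2\cup L_3$ lies in the union $\mathcal G$ of finitely many coordinate hyperplanes of $C$.

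The points lying on three or more of these coordinate hyperplanes form a set of dimension at most $n-3$. Hence some point $z\in Z$ near $p$ lies on at most two of them. A small open box $O\subset C$ about $z$ is then divided by $\mathcal G$ into at most four components, whose union is dense in $O$. Each component lies in one of the six sectors of $Q\setminus(L_1\cup L_2\cup L_3)$. But all six sectors meet $O$ in nonempty open sets. This contradiction completes the proof.
\end{proof}

\section{Characterizing hierarchically hyperbolic buildings}

All the ingredients of the classification are now in place.

\begin{thmmain}[Thick buildings]
For a thick building $\Delta$ of type $(W,S)$, the following are equivalent:
\begin{enumerate}
\item $\Delta$ is a hierarchically hyperbolic space.
\item $\Delta$ is a coarse median space of finite rank.
\item No subset of $S$ is higher affine.
\end{enumerate}
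\end{thmmain}

\begin{proof}
The implication $(1)\Rightarrow(2)$ holds for all hierarchically hyperbolic spaces \cite[\S7]{BHS2}, and $(2)\Rightarrow(3)$ is Proposition \ref{prop:obstruction}. If (3) holds, then every space in the structure of Theorem \ref{th:structure} is uniformly hyperbolic, which gives (1).
\end{proof}

In particular, a thick building with a higher affine residue is not quasi-isometric to any finite-dimensional CAT(0) cube complex.

We finish with the application to groups. A \define{hierarchically hyperbolic group} is a group acting metrically properly and coboundedly on a hierarchically hyperbolic space, preserving the structure and with finitely many orbits of domains.

\begin{corgroups}[Uniform lattices]
Let $\Gamma$ act properly and cocompactly, preserving types, on a locally finite building with no higher affine residues. Then $\Gamma$ is a hierarchically hyperbolic group. In particular, it has a largest acylindrical action on a hyperbolic space.
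\end{corgroups}

\begin{proof}
The invariant structure of Theorem \ref{th:structure} is hierarchically hyperbolic in this case. A domain is determined by its type together with any chamber of its product region. There are finitely many orbits of chambers, and hence finitely many orbits of domains. The last statement is the theorem of Abbott, Behrstock and Durham that every hierarchically hyperbolic group has a largest acylindrical action \cite{ABD}.
\end{proof}

\end{document}
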